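\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dg}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\title{Quantum Ergodicity and Abnormal Curves\\ on Engel and Cartan Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quantum ergodicity theorem for sub-Laplacians of step three, namely on
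closed manifolds with growth vector $(2,3,4)$ or $(2,3,5)$. For an arbitrary metric we
identify the classical flow that governs high energy time correlations. It runs along
abnormal curves and in general has turning points. This gives a necessary and
sufficient geometric condition for all orthonormal bases of
$o(\sqrt\lambda)$-quasimodes to be quantum ergodic. On an Engel manifold the condition
is that the unit speed abnormal flow preserves Popp's measure and is ergodic. An example
shows that ergodicity of the abnormal foliation alone is not enough, even for exact
eigenfunctions.
\end{abstract}

\section{Introduction}

A sub-Riemannian structure on a closed manifold $M$ consists of a bracket generating
subbundle $D\subset TM$ and a Euclidean metric on it. Together with a smooth positive
measure $\mu$ it defines a sub-Laplacian. If $D$ has rank two and $X_1,X_2$ is a local
orthonormal frame, this is the operator
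\begin{equation}\label{Delta}
\Delta=X_1^*X_1+X_2^*X_2\qquad\text{on }L^2(M,\mu)\,.
\end{equation}
By H\"ormander's theorem it has eigenvalues $\lambda_1\le\lambda_2\le\dots\to\infty$ and
an orthonormal basis of smooth eigenfunctions $\varphi_j$. The problem of quantum
ergodicity is to find a classical flow whose ergodicity forces the measures
$|\varphi_j|^2\mu$ to equidistribute along a subsequence of density one.

For the Laplacian of a Riemannian metric the answer is the geodesic flow
\cite{Sh,Z1,CdV}. For a sub-Laplacian most eigenfunctions concentrate where the
principal symbol vanishes, and a different flow is needed. Colin de Verdi\`ere,
Hillairet and Tr\'elat \cite{CHT1} proved that on a contact three-manifold it is the
Reeb flow. The question of what happens in other geometries, and of the role of
abnormal curves, goes back to their work. Savale \cite{Sa} treated four-dimensional
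quasi-contact structures. In both cases one bracket suffices to span $TM$.

We consider the first geometries in which two brackets are needed. These are the Engel
distributions in dimension four and the Cartan distributions in dimension five. They
are the generic germs of plane fields in these dimensions. To our knowledge no quantum
ergodicity theorem was known for either class, or for any other equiregular structure
of step larger than two.

The mechanism can be described as follows. A typical state of energy $\lambda$
oscillates at a covector $\xi$ of size $r\sim\lambda^{3/2}$ which annihilates
$D+[D,D]$. This covector singles out a direction in $D$, the abnormal direction. If $a$
is the momentum in that direction and $y$ the transverse coordinate in $D$, then
$\Delta$ looks locally like the quartic oscillator
\begin{equation}\label{osc}
H(r,a)=-\partial_y^2+\Big(a+\tfrac12\, r y^2\Big)^2\qquad\text{on }L^2(\R)\,.
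\end{equation}
Its eigenvalues $E_n(r,a)$ form bands. The oscillation in $y$ takes a time of order
$\lambda^{-1}$. On the longer time scale $\lambda^{-1/2}$ one expects the band index to
be conserved, while the state drifts along an abnormal curve with velocity
$\partial_aE_n$.

On the flat model $r$ and $a$ are constants of motion. On a curved manifold $\xi$ is
transported along the curve and its length $r$ changes. Since $E_n\ge c\,r^{2/3}$, the
state has to turn back when $r$ becomes too large, like a charged particle in a
magnetic mirror. It may then be trapped on a finite arc, however chaotic the abnormal
curves are.

The family (\ref{osc}) and its link with abnormal curves are due to Montgomery
\cite{Mo1}. The drift was established for prepared states in the flat Martinet model by
Colin de Verdi\`ere and Letrouit \cite{CL}, and for semiclassical measures on the Engel
group by Benedetto \cite{Be}. The spectral theory of the Engel group is developed in
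\cite{BBGL}. A term analogous to the mirror force occurs in the quasi-contact flow of
\cite{Sa}.

Our first result makes the picture above precise for every metric on a closed Engel or
Cartan manifold. Time correlations, averaged over the states of energy at most
$\lambda$, converge to those of an explicit flow (Theorem \ref{Egorov}). The second
result is the criterion for quantum ergodicity (Theorem \ref{QE}): there must be no
mirror force, and almost every abnormal curve must equidistribute. As in the Riemannian
converse of Sunada and Zelditch \cite{Su,Z2}, necessity involves transitions between
nearby levels. We express it in terms of quasimodes.

The proof treats the decoupling of the bands and the motion inside a band as separate
steps, as is done in adiabatic theory \cite{Ka,ST}. The reduction of an operator-valued
symbol to its diagonal part is used for sub-Laplacians on groups in \cite{FF}. We need
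no normal form and no subprincipal calculus. We work with differential operators and
with the leading term of the heat kernel. The one commutator that is hard to compute is
determined indirectly, from the vanishing of traces of commutators.

Section 2 defines the flow and states the theorems. Section 3 specializes them and
gives examples. All longer proofs are in Section 4.

\section{Main results}

Throughout we assume the following.

\begin{itemize}\em
\item[\bf G] $M$ is a closed connected smooth manifold of dimension $d\in\{4,5\}$, and
$D\subset TM$ is a smooth subbundle of rank two with a smooth Euclidean metric. At every
point $D^2:=D+[D,D]$ has rank three and $D^2+[D,D^2]=TM$.
\end{itemize}

The case $d=4$ is the Engel case and $d=5$ is the Cartan case. No orientability is
required, and $\mu$ is arbitrary. We write $Q=3d-5$ for the homogeneous dimension and
$N(\lambda)$ for the number of $j$ with $\lambda_j\le\lambda$. Scalar products are
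linear in the second argument.

For a local orthonormal frame $X_1,X_2$ of $D$ put
\[
X_3=[X_1,X_2]\,,\qquad Y_1=[X_1,X_3]\,,\qquad Y_2=[X_2,X_3]\,.
\]
Let $\Sigma\subset T^*M$ be the annihilator of $D^2$ with the zero section removed. For
$\xi\in\Sigma$ define
\[
|\xi|^2=\xi(Y_1)^2+\xi(Y_2)^2\,,\qquad
u(\xi)=|\xi|^{-1}\big(\xi(Y_1)X_2-\xi(Y_2)X_1\big)\in D\,.
\]
A change of frame by $O\in O(2)$ multiplies $(\xi(Y_1),\xi(Y_2))$ by $(\det O)\,O$.
Hence the norm $|\xi|$ and the unit vector $u(\xi)$ do not depend on the frame.

We denote by $d\xi$ the Lebesgue measure of this norm on the fibers of $\Sigma$. Let
$\vol$ be the density on $M$ that gives volume one to $X_1,X_2,X_3$ completed by a basis
of $TM/D^2$ orthonormal for the dual norm. Up to a constant it is Popp's measure
\cite{Mo2}. We write $\langle f\rangle=\vol(M)^{-1}\int f\,d\vol$.

For a vector field $X$ let $p_X(\xi)=\xi(X)$, and let $\vec p_X$ be the Hamiltonian
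vector field of $p_X$. It projects to $X$, and $\vec p_X\,p_Y=p_{[X,Y]}$. The
\emph{abnormal vector field} on $\Sigma$ is
\[
W=|\xi|^{-1}\big(\xi(Y_1)\,\vec p_{X_2}-\xi(Y_2)\,\vec p_{X_1}\big)\,.
\]
It is independent of the frame. It is tangent to $\Sigma$, because $Wp_{X_i}=0$ on
$\Sigma$ for $i=1,2,3$. It projects to $u(\xi)$, and the projections of its orbits are
the abnormal curves, run at unit speed.

Since $W$ commutes with positive dilations of the fibers, it induces a vector field
$W_S$ on $S=\Sigma/\R_+$. The space $S$ is a double cover of $M$ if $d=4$ and a circle
bundle if $d=5$. We give it the measure $\nu$ obtained from $\vol$ and the uniform
measure on the unit spheres of the fibers. The rate at which $W$ stretches covectors is
\[
\kappa=W\log|\xi|\in C^\infty(S)\,.
\]

\medskip
\noindent{\em (i) The effective dynamics}
\smallskip

For $r>0$ and $a\in\R$ the operator (\ref{osc}) has simple eigenvalues
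$E_1(r,a)<E_2(r,a)<\dots$, which are real analytic in $(r,a)$. From now on $r=|\xi|$.
The classical phase space and its measure are
\[
\Omega=\big\{(n,\xi,a)\in\mathbb N\times\Sigma\times\R:\ E_n(r,a)<1\big\}\,,\qquad
dm=(2\pi)^{1-d}\,r\,da\,d\xi\,d\vol\,,
\]
with counting measure in $n$. On $\Omega$ we consider the vector field
\begin{equation}\label{L}
\cL=(\partial_aE_n)\,W-\kappa\,r\,(\partial_rE_n)\,\partial_a\,.
\end{equation}
The first term is the drift and the second is the mirror force.

\begin{proposition}\label{flow}
The vector field $\cL$ generates a complete flow $\Phi^t$ on $\Omega$, which preserves
$E_n$ and $m$. Moreover $\operatorname{div}_\nu W_S=-(d-2)\kappa$. In particular,
$\kappa\equiv0$ if and only if $W_S$ preserves $\nu$.
\end{proposition}

The measure $m$ is finite, and $N(\lambda)\sim m(\Omega)\lambda^{Q/2}$. This is
M\'etivier's Weyl law \cite{Me}, and it also follows from Lemma \ref{trace} below.

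Let $A$ be a classical pseudodifferential operator of order zero with principal symbol
$f$, for instance multiplication by $f\in C^\infty(M)$. We regard $f$ as the function
$(n,\xi,a)\mapsto f(\xi)$ on $\Omega$. Define finite measures on $\R$ by
\begin{align*}
\sigma^A_\lambda&=\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}\ \sum_k
|\langle\varphi_k,A\varphi_j\rangle|^2\,\delta_{(\lambda_k-\lambda_j)/\sqrt\lambda}\,,\\
\int e^{its}\,d\sigma^f(s)&=\frac1{m(\Omega)}\int_\Omega\bar f\,(f\circ\Phi^t)\,dm\,.
\end{align*}

\begin{theorem}\label{Egorov}
Assume {\bf G}. Then $\sigma^A_\lambda\to\sigma^f$ weakly as $\lambda\to\infty$.
Equivalently, for every $t\in\R$,
\[
\lim_{\lambda\to\infty}\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}
\big\langle A\varphi_j,\,e^{it\Delta/\sqrt\lambda}Ae^{-it\Delta/\sqrt\lambda}
\varphi_j\big\rangle
=\frac1{m(\Omega)}\int_\Omega\bar f\,(f\circ\Phi^t)\,dm\,.
\]
\end{theorem}

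\medskip
\noindent{\em (ii) Quantum ergodicity}

\begin{definition}\label{def}
An \emph{approximate eigenbasis} is an orthonormal basis $(\psi_j)$ of $L^2(M,\mu)$,
contained in the domain of $\Delta$, such that
$\|(\Delta-\lambda_j)\psi_j\|=o(\sqrt{\lambda_j})$. It is \emph{quantum ergodic} if
\begin{equation}\label{var}
\lim_{\lambda\to\infty}\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}
\Big|\int_M f\,|\psi_j|^2\,d\mu-\langle f\rangle\Big|^2=0
\qquad\text{for all }f\in C^\infty(M)\,.
\end{equation}
\end{definition}

By the usual diagonal argument, (\ref{var}) says that $|\psi_j|^2\mu$ converges weakly
to $\vol/\vol(M)$ along a subsequence of density one. The geometric condition is the
following.

\begin{itemize}\em
\item[\bf E] $W_S$ preserves $\nu$, and for $\nu$-almost every point of $S$ the abnormal
curve $\gamma$ issued from it satisfies
$\ T^{-1}\int_0^Tf(\gamma(s))\,ds\to\langle f\rangle$ as $T\to\infty$, for all
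$f\in C^\infty(M)$.
\end{itemize}

By Birkhoff's theorem, {\bf E} holds whenever $\nu$ is invariant and ergodic.

\begin{theorem}\label{QE}
Assume {\bf G}. Every approximate eigenbasis is quantum ergodic if and only if {\bf E}
holds. In particular, under {\bf E} every orthonormal basis of eigenfunctions of
$\Delta$ is quantum ergodic.
\end{theorem}

When {\bf E} fails, the theorem provides an approximate eigenbasis that is not quantum
ergodic. We do not prove that an exact eigenbasis with this property always exists.
Proposition \ref{counter} below gives a family of metrics for which it does.

\section{Consequences and examples}

On an Engel manifold the vectors $u(\xi)$ over a point are $\pm Z$ for a single unit
vector $Z$. The abnormal curves are therefore the leaves of a one-dimensional foliation.
We call it ergodic if every measurable union of leaves has zero or full volume.

\begin{corollary}\label{Engel}
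On a closed Engel manifold, every approximate eigenbasis is quantum ergodic if and only
if $\operatorname{div}_{\vol}Z=0$ and the abnormal foliation is ergodic.
\end{corollary}

Indeed, $W_S$ preserves $\nu$ exactly when $\operatorname{div}_{\vol}Z=0$. Assume this.
The map $\xi\mapsto-\xi$ reverses the flow, and forward and backward time averages agree
almost everywhere. So the time average of $f\in C^\infty(M)$ descends to a function on
$M$ which is constant along leaves. It is the orthogonal projection of $f$ onto the
space of such functions. Hence {\bf E} holds exactly when this space consists of the
constants.

Theorem \ref{Egorov} also gives equidistribution in phase space. The proof is in
Section 4.4.

\begin{corollary}\label{micro}
Suppose that $W_S$ preserves $\nu$. Let $A$ be a self-adjoint classical
pseudodifferential operator of order zero. If the time average of its principal symbol
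along $W_S$ equals a constant $f_0$ almost everywhere, then for every approximate
eigenbasis
\[
\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}|\langle\psi_j,A\psi_j\rangle-f_0|^2
\longrightarrow0\,.
\]
\end{corollary}

In the examples, $F$ is a closed connected oriented Riemannian surface with curvature
$K$ and unit tangent bundle $UF$. We write $X$ for the geodesic vector field, $V$ for
the generator of rotations in the fibers, and $X_\perp=[V,X]$. Then $[V,X_\perp]=-X$ and
$[X,X_\perp]=KV$.

\medskip
\noindent{\em (i) A quantum ergodic Engel manifold.}
\smallskip

Let $K<0$, let $M=UF\times S^1_\theta$, and let $w$ be a smooth positive function on
$F$. Declare
\begin{equation}\label{ex}
X_1=V\,,\qquad X_2=w\,(X+\partial_\theta)
\end{equation}
orthonormal, and let $\mu$ be the product of the Liouville measure and $d\theta$. Then
$X_3=wX_\perp$, $Y_1=-wX$ and $Y_2\in D^2$, so {\bf G} holds. The distribution is a
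Lorentz prolongation, cf.\ \cite{Mi}. For $\xi\in\Sigma$ one has
\begin{equation}\label{exnorm}
|\xi|=w\,|\xi(\partial_\theta)|\,,\qquad u(\xi)=\pm X_2\,,\qquad\kappa=\pm Xw\,.
\end{equation}
The abnormal foliation is the orbit foliation of $X+\partial_\theta$, whatever $w$ is.
It is ergodic because the geodesic flow is mixing. Taking $w=1$, we conclude that every
eigenbasis of $-V^2-(X+\partial_\theta)^2$ is quantum ergodic.

\medskip
\noindent{\em (ii) The same abnormal curves without quantum ergodicity.}

\begin{proposition}\label{counter}
If $w$ in (\ref{ex}) is not constant, then no orthonormal basis of joint eigenfunctions
of $\Delta$ and $\partial_\theta^2$ is quantum ergodic.
\end{proposition}

Such bases exist, since $\Delta$ commutes with $\partial_\theta$. Thus an arbitrarily
small smooth change of the metric can destroy quantum ergodicity while leaving the
ergodic abnormal foliation unchanged. The proof is at the end of Section 4.4.

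\medskip
\noindent{\em (iii) Rolling surfaces.}
\smallskip

Let $F$ and $F'$ have constant negative curvatures $K\ne K'$. Let $M$ be the quotient of
$UF\times UF'$ by the circle action generated by $V+V'$. The orthonormal fields $X+X'$
and $X_\perp+X'_\perp$ define a Cartan structure on $M$. It describes rolling without
slipping or twisting, and its abnormal curves are the rollings along geodesics
\cite{BH}.

Let $\alpha,\alpha'$ be the canonical contact forms. Then $\Sigma$ is parametrized by
the covectors $k(\alpha-\alpha')$, $k>0$, at the points of $UF\times UF'$. They have
norm $k|K-K'|$ and are invariant under the flow of $X+X'$. Hence $\kappa=0$, and up to
sign $W_S$ generates the product of the two geodesic flows. This flow is ergodic, so
every eigenbasis is quantum ergodic.

\section{Proofs}

\subsection{The classical flow}

Rescaling $y$ gives $E_n(r,a)=r^{2/3}e_n(ar^{-1/3})$ with $e_n(\beta)=E_n(1,\beta)$. The
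function $e_1$ is positive and satisfies $e_1(\beta)\ge\beta^2$ for $\beta\ge0$. By the
harmonic approximation in the two wells, $e_1(\beta)\sim(2|\beta|)^{1/2}$ as
$\beta\to-\infty$, cf.\ \cite{Mo1,BBGL}. Thus $e_n(\beta)\ge c(1+|\beta|)^{1/2}$, and
therefore
\begin{equation}\label{bounds}
r\le C E_n^{3/2}\,,\qquad |ra|\le CE_n^2\,.
\end{equation}
Each $e_n$ is analytic and nonconstant, so $\partial_aE_n\neq0$ almost everywhere.

Let $\chi_n$ be the real normalized eigenfunctions of $H(r,a)$. The Feynman--Hellmann
formula and homogeneity give
\begin{equation}\label{FH}
\partial_aE_n=2\big\langle\chi_n,(a+\tfrac12ry^2)\chi_n\big\rangle\,,\qquad
|\partial_aE_n|\le2\sqrt{E_n}\,,\qquad 3r\partial_rE_n+a\partial_aE_n=2E_n\,.
\end{equation}

\begin{proof}[Proof of Proposition \ref{flow}]
Write $p_i=p_{X_i}$ and consider, locally on $T^*M$, the function
$q=p_{Y_1}p_2-p_{Y_2}p_1-\frac12p_3^2$. Its Hamiltonian vector field $\vec q$ equals
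$rW$ on $\Sigma$, and
\begin{align*}
\vec q\,p_1&=p_{[X_1,Y_2]}\,p_1-p_{[X_1,Y_1]}\,p_2\,,\\
\vec q\,p_2&=p_{[X_2,Y_2]}\,p_1-p_{[X_2,Y_1]}\,p_2\,,\\
\vec q\,p_3&=p_{[X_3,Y_2]}\,p_1-p_{[X_3,Y_1]}\,p_2\,.
\end{align*}
The Jacobi identity gives $[X_1,Y_2]=[X_2,Y_1]$, so this linear system for
$(p_1,p_2,p_3)$ has trace zero. Hence $\vec q$ preserves the product of the Liouville
measure with $\delta(p_1)\delta(p_2)\delta(p_3)$, which is the measure $d\xi\,d\vol$ on
$\Sigma$. It follows that $W$ preserves $r\,d\xi\,d\vol$, a constant multiple of
$r^{d-3}dr\,d\nu$. Since $W=W_S+\kappa r\partial_r$, this means
$\operatorname{div}_\nu W_S=-(d-2)\kappa$.

Using $Wr=\kappa r$ we get $\cL E_n=0$ and
\[
\operatorname{div}_m\cL
=\kappa r\,\partial_r\partial_aE_n-\kappa r\,\partial_a\partial_rE_n=0\,.
\]
Along a trajectory in $\Omega$ we have $|\frac{d}{dt}\log r|\le2\max|\kappa|$ by
(\ref{FH}), and $|a|\le C/r$ by (\ref{bounds}). So the flow is complete.
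\end{proof}

\begin{lemma}\label{classical}
Condition {\bf E} holds if and only if, for every $f\in C^\infty(M)$, the time average
of $f$ along $\Phi^t$ equals $\langle f\rangle$ almost everywhere on $\Omega$.
\end{lemma}

\begin{proof}
In both statements the exceptional null set can be chosen independently of $f$, because
$C(M)$ is separable.

Suppose first that $\kappa\equiv0$. Then $n,r,a$ are conserved, and $\Phi^t$ moves along
$W_S$ at the constant speed $\partial_aE_n$, which is nonzero almost everywhere. The
measure $m$ is the product of $\nu$ and a measure in $(n,r,a)$. Forward and backward
averages along $W_S$ agree almost everywhere. So the two statements are equivalent.

Suppose now that $\kappa\not\equiv0$, so that {\bf E} fails. We show that periodic
orbits of $\Phi^t$ fill a set of positive measure. This will finish the proof, because
time averages along such an orbit are given by a measure on $M$ carried by a curve, and
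that measure is not a multiple of $\vol$.

Let $\beta_0$ be a global minimum point of $e_1$, and put
\[
\Gamma=\{(1,\xi,a)\in\Omega:\ a=\beta_0r^{1/3},\ \kappa(\xi)\ne0\}\,.
\]
This is a nonempty hypersurface. On it $\partial_aE_1=0$, so (\ref{FH}) gives
$\cL=-\frac23\kappa E_1\partial_a$. Thus $\cL$ is transverse to $\Gamma$. By
Poincar\'e recurrence applied to a flow box, there is a set of positive measure whose
trajectories cross $\Gamma$ infinitely often.

Take such a trajectory, with energy $E$. Its covector is $\Psi^{s(t)}\xi_0$, where
$\Psi$ is the flow of $W$ and $\dot s=\partial_aE_1$. Put $\rho(s)=|\Psi^s\xi_0|$ and
$I=s(\R)$. Conservation of energy gives
\[
\rho(s)\le r_*:=\big(E/e_1(\beta_0)\big)^{3/2}\qquad\text{for }s\in I\,.
\]
At a crossing we have $\rho=r_*$ and $\rho'=\kappa\rho\ne0$. The corresponding $s$ must
therefore be an endpoint of the interval $I$. Among any three crossings, two have the
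same $s$. They have the same covector and the same $a=\beta_0r_*^{1/3}$. Hence the
trajectory is periodic.
\end{proof}

\subsection{Decoupling of the bands}

We first recall the symbol calculus for differential operators, see e.g.\ \cite{DH}. Let
$\cD^w$ be the space of operators that are locally sums of terms
$gX_{i_1}\cdots X_{i_k}$, with $g$ smooth, $i_l\in\{1,2\}$ and $k\le w$. Then
$\Delta\in\cD^2$, and every vector field lies in $\cD^3$. Let
\[
\mathfrak g_x=D_x\oplus(D^2_x/D_x)\oplus(T_xM/D^2_x)
\]
be the graded nilpotent Lie algebra at $x$, and let $G_x$ be its simply connected group.

By the Poincar\'e--Birkhoff--Witt theorem, $\cD^w/\cD^{w-1}$ is the space of smooth
sections $x\mapsto\hat P_x$ of the degree $w$ part of the enveloping algebra of
$\mathfrak g_x$. This symbol map respects products and adjoints. In privileged
coordinates at $x$, with dilations $\delta_\eps$, the pullback of $\eps^wP$ by
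$\delta_\eps$ converges to the left invariant operator $\hat P_x$ on $G_x$.

For $\xi\in\Sigma_x$ choose the frame with $X_2=u(\xi)$ at $x$. Then $\xi(Y_1)=r$ and
$\xi(Y_2)=0$. For $a\in\R$ define a representation $\pi=\pi_{\xi,a}$ of $\mathfrak g_x$
on $L^2(\R)$ by
\[
\pi(X_1)=\partial_y\,,\quad\pi(X_2)=i\big(a+\tfrac12ry^2\big)\,,\quad\pi(X_3)=iry\,,\quad
\pi(Y)=i\xi(Y)\ \text{ for }Y\in T_xM/D_x^2\,.
\]
Then $\pi(\hat\Delta_x)=H(r,a)$. Changing the sign of $X_1$ gives an equivalent
representation.

Let $k_t(x,x')$ be the kernel of $e^{-t\Delta}$ with respect to $\mu$. We use three
known facts.

\begin{itemize}
\item[(a)] \emph{Gaussian bounds} \cite{JS}. For $P\in\cD^w$, acting on the first
variable, and $0<t\le1$,
\[
|Pk_t(x,x')|\le Ct^{-(Q+w)/2}\exp\big(-c\operatorname{dist}(x,x')^2/t\big)\,.
\]
Here $\operatorname{dist}$ is the sub-Riemannian distance, and balls of radius
$\rho\le1$ have measure comparable to $\rho^Q$.

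\item[(b)] \emph{Nilpotent approximation} \cite{CHT2}. In privileged coordinates at $x$,
the functions $\eps^Qk_{\eps^2t}(\delta_\eps z,\delta_\eps z')$ converge locally
uniformly with all derivatives. The limit is the heat kernel of $\hat\Delta_x$ with
respect to the Haar measure $\hat\mu_x=\lim\eps^{-Q}\delta_\eps^*\mu$. It is given by
convolution with a Schwartz function.

\item[(c)] \emph{Fourier inversion} \cite[Section 4.3]{CG}. Let $T$ be a left invariant
operator on $G_x$ with Schwartz convolution kernel. Its integral kernel with respect to
the Haar measure induced by $\vol$ has the diagonal value
\[
(2\pi)^{1-d}\int_{\Sigma_x}\int_\R\tr\pi_{\xi,a}(T)\;r\,da\,d\xi\,.
\]
\end{itemize}

The measure in (c) is read off from the coadjoint orbits. The orbit of $\pi_{\xi,a}$
consists of the points $(p_1,p_2,p_3,\xi)$ with $p_1\in\R$, $p_2=a+\frac12ry^2$ and
$p_3=ry$. Its canonical measure is $dp_1\,dy/2\pi$, and
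$dp_1\,dp_2\,dp_3=r\,dp_1\,dy\,da$.

Put $\eps=\lambda^{-1/2}$. Let $\cA$ be the algebra of finite sums
$B=\sum_w\eps^wP_w$ with $P_w\in\cD^w$. The symbol $\hat B$ is the sum of the degree $w$
symbols of the $P_w$. Elements of $\eps\cA\subset\cA$ have symbol zero. The
\emph{diagonal part} of $B$ is the function
\[
B^\dg(n,\xi,a)=\big\langle\chi_n,\pi_{\xi,a}(\hat B)\chi_n\big\rangle
\qquad\text{on }\Omega\,.
\]

Let $\Pi$ be the spectral projection of $\eps^2\Delta$ on $[0,1]$. We equip the
Hilbert--Schmidt operators with the scalar product
$\langle T,T'\rangle_\eps=\eps^Q\Tr(T^*T')$, and we write
$T_{kj}=\langle\varphi_k,T\varphi_j\rangle$. Let $\cN$ be the orthogonal projection in
this space which keeps the entries $T_{kj}$ with
$\eps^2|\lambda_k-\lambda_j|\le\eps^{1/2}$ and sets all others to zero. The next lemma
says that only the diagonal part of a symbol contributes to these entries.

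\begin{lemma}\label{trace}
For $B,B'\in\cA$ one has $B^\dg\in L^2(m)$ and
\begin{align}
\lim_{\eps\to0}\ \langle B'\Pi,B\Pi\rangle_\eps
&=\int_\Omega\big\langle\pi(\hat B')\chi_n,\pi(\hat B)\chi_n\big\rangle\,dm\,,
\label{T1}\\
\limsup_{\eps\to0}\ \|\cN(B\Pi)\|_\eps&\le\|B^\dg\|_{L^2(m)}\,.\label{T2}
\end{align}
\end{lemma}

\begin{proof}
Consider the positive measures on $[0,\infty)^2$
\begin{align*}
\tau_\eps&=\eps^Q\sum_{k,j}|B_{kj}|^2\,\delta_{(\eps^2\lambda_k,\,\eps^2\lambda_j)}\,,\\
\tau&=(2\pi)^{1-d}\int_{\Sigma\times\R}\ \sum_{n',n}
|\langle\chi_{n'},\pi(\hat B)\chi_n\rangle|^2\,\delta_{(E_{n'},E_n)}\ r\,da\,d\xi\,d\vol\,.
\end{align*}
For $s,t>0$ the Laplace transform of $\tau_\eps$ at $(s,t)$ is
\[
\eps^Q\Tr\big(B^*e^{-s\eps^2\Delta}Be^{-t\eps^2\Delta}\big)
=\eps^Q\iint(B^*k_{s\eps^2})(x,x')\,(Bk_{t\eps^2})(x',x)\,d\mu(x')\,d\mu(x)\,.
\]
By (a), $\eps^Q$ times the inner integral is bounded uniformly in $x$ and $\eps$. The
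contribution of $\operatorname{dist}(x,x')\ge R\eps$ is uniformly small for large $R$.

On the remaining ball substitute $x'=\delta_\eps z$ and use (b). It follows that
$\eps^Q$ times the inner integral converges to the diagonal value of the kernel of
$\hat B_x^*e^{-s\hat\Delta_x}\hat B_xe^{-t\hat\Delta_x}$ with respect to $\hat\mu_x$.
The product of this value with $d\mu(x)$ is unchanged if $\mu$ is replaced by $\vol$. By
dominated convergence and (c), the Laplace transform of $\tau_\eps$ converges to that of
$\tau$. The same holds for $s=0$ and $t>0$, by applying (a)--(c) to
$(B^*Bk_{t\eps^2})(x,x)$.

Denote the coordinates on $[0,\infty)^2$ by $(E',E)$. By the continuity theorem for
Laplace transforms, the finite measures $e^{-E}\tau_\eps$ converge weakly to
$e^{-E}\tau$. The line $E=1$ is $\tau$-null. Hence
$\tau_\eps(E\le1)\to\tau(E\le1)<\infty$. This is (\ref{T1}) for $B'=B$, and it shows
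$B^\dg\in L^2(m)$. Polarization gives the general case.

For each $\eta>0$ the set $\{E\le1,\ |E'-E|\le\eta\}$ is closed, so
\[
\limsup_{\eps\to0}\|\cN(B\Pi)\|_\eps^2\le\tau\big(E\le1,\ |E'-E|\le\eta\big)\,.
\]
As $\eta\to0$ the right side tends to $\tau(E'=E\le1)$. Since the eigenvalues of
$H(r,a)$ are simple, this equals $\|B^\dg\|^2_{L^2(m)}$.
\end{proof}

Taking $B=B'=1$ gives $m(\Omega)<\infty$ and $\eps^QN(\eps^{-2})\to m(\Omega)$.

\subsection{Motion inside a band}

The element $\frac12X_3^2-Y_1X_2+Y_2X_1$ of the enveloping algebra of $\mathfrak g_x$
does not depend on the frame. It commutes with $X_1$ and $X_2$, so it is central. In
$\pi_{\xi,a}$ it acts as the scalar $ra$. Choose an operator $C_0\in\cD^4$ with this
symbol.

Let $\cS\subset\cA$ be the algebra generated by the elements in the first row of the
following table. Here $g$ ranges over $C^\infty(M)$ and $Y$ over all smooth vector
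fields.
\[
\begin{array}{c|cccc}
B&\ g\ &\ -i\eps^3Y\ &\ \eps^2\Delta\ &\ \eps^4C_0\ \\ \hline
B^\dg&g&\xi(Y)&E_n&ra
\end{array}
\]
For $B\in\cS$ the operator $\pi(\hat B)$ is diagonal in the basis $(\chi_n)$.
Consequently, for $B\in\cS$ and $R\in\cA$,
\begin{equation}\label{mult}
(BR)^\dg=(RB)^\dg=B^\dg R^\dg\,,\qquad
\langle B\Pi,R\Pi\rangle_\eps\to\langle B^\dg,R^\dg\rangle_{L^2(m)}\,.
\end{equation}
We also write $\cL$ for the skew-adjoint generator of the unitary group
$b\mapsto b\circ\Phi^t$ on $L^2(m)$.

\begin{lemma}\label{core}
For $B\in\cS$ the functions $B^\dg$ and $\cL B^\dg$ are bounded. The space
$\cS^\dg=\{B^\dg:B\in\cS\}$ is a core for $\cL$.
\end{lemma}

\begin{proof}
It suffices to check boundedness for the generators. This follows from (\ref{bounds})
and (\ref{FH}). For the last generator note that
\[
\cL(ra)=\tfrac23\,\kappa\,\big(2\,ra\,\partial_aE_n-rE_n\big)\,.
\]

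Choose real functions $g_1,\dots,g_l$ which embed $M$, and real vector fields
$Y^{(1)},\dots,Y^{(l')}$ which span $TM$. Define
\[
\iota=\big(g_1,\dots,g_l,\ \xi(Y^{(1)}),\dots,\xi(Y^{(l')}),\ ra,\ E_n\big):
\ \Omega\to\R^{l+l'+2}\,.
\]
The first $l+l'$ components determine $\xi$. The next one determines $a$, since $r>0$.
The last one determines $n$. The eigenvalues are simple and continuous, so a convergent
sequence in $\iota(\Omega)$ with limit in $\iota(\Omega)$ eventually has constant $n$.
Thus $\iota$ is a smooth embedding.

It follows that every $b\in C_c^\infty(\Omega)$ can be written as
$\tilde b\circ\iota$ with $\tilde b$ smooth on $\R^{l+l'+2}$. Approximate $\tilde b$ by
polynomials in the $C^1$ norm on a ball containing $\iota(\Omega)$. Since $\cL\iota$ is
bounded and $m$ is finite, $b$ lies in the graph closure of $\cS^\dg$. Finally,
$C_c^\infty(\Omega)$ is dense in $L^2(m)$ and invariant under the flow, so it is a core.
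\end{proof}

For $B\in\cS$ put $\dot B=i\eps[\Delta,B]$. If $P\in\cD^w$ has central symbol, then the
degree $w+2$ symbol of $[\Delta,P]$ vanishes, so $[\Delta,P]\in\cD^{w+1}$. Every
generator of $\cS$ either has central symbol or commutes with $\Delta$. By the Leibniz
rule, $\dot B\in\cA$ for all $B\in\cS$.

\begin{lemma}\label{comm}
For every $B\in\cS$ one has $(\dot B)^\dg=\cL B^\dg$ almost everywhere.
\end{lemma}

\begin{proof}
By (\ref{mult}) both sides obey the Leibniz rule, so it suffices to treat the
generators. For $\eps^2\Delta$ both sides vanish.

For the next two we use the frame with $X_2=u(\xi)$ at the base point. Then
$W=\vec p_{X_2}$ at $\xi$. Since $\chi_n$ is real, and by (\ref{FH}),
\[
\langle\chi_n,\pi(X_1)\chi_n\rangle=0\,,\qquad
\langle\chi_n,\pi(X_2)\chi_n\rangle=\tfrac i2\,\partial_aE_n\,.
\]
Locally $\Delta+X_1^2+X_2^2\in\cD^1$. Hence
\[
[\Delta,g]\equiv-2\sum_{i=1}^2(X_ig)X_i\mod\cD^0\,,\qquad
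[\Delta,Y]\equiv-2\sum_{i=1}^2[X_i,Y]\,X_i\mod\cD^3\,.
\]
For $B=g$ this gives $(\dot B)^\dg=(\partial_aE_n)X_2g=\cL g$. For $B=-i\eps^3Y$ it
gives $(\dot B)^\dg=(\partial_aE_n)\,\xi([X_2,Y])=\cL p_Y$.

It remains to treat $B_1=\eps^4C_0$. Put $\zeta=(\dot B_1)^\dg-\cL(ra)\in L^2(m)$. For
any $B\in\cS$ we have $\Tr(\Pi\dot B\Pi)=0$, and hence $\int(\dot B)^\dg\,dm=0$ by
(\ref{mult}). We also have $\int\cL B^\dg\,dm=0$, because $m$ is finite and invariant.

Apply these two identities to $B=B_0B_1^{k+1}$, where $k\ge0$ and $B_0$ is a product of
generators of the first three types. By the cases already proved,
\[
0=\int_\Omega\big((\dot B)^\dg-\cL B^\dg\big)\,dm
=(k+1)\int_\Omega B_0^\dg\,(ra)^k\,\zeta\,dm\,.
\]
The functions $B_0^\dg(ra)^k$ span $\cS^\dg$, which is dense in $L^2(m)$. So $\zeta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Egorov}]
Let $\cL_\eps$ be the skew-adjoint operator on the Hilbert--Schmidt space which
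multiplies the entry $T_{kj}$ by $i\eps(\lambda_k-\lambda_j)$. It commutes with $\cN$.
The spectral measure of $-i\cL_\eps$ in the vector $A\Pi$ is
$\eps^QN(\lambda)\,\sigma^A_\lambda$. The spectral measure of $-i\cL$ in the vector $f$
is $m(\Omega)\,\sigma^f$.

We first prove the corresponding convergence for $B\in\cS$. Since
$\cL_\eps(B\Pi)=\dot B\Pi$, the definition of $\cN$ and (\ref{T1}) give
\begin{equation}\label{tight}
\|(1-\cN)(B\Pi)\|_\eps\le\eps^{1/2}\|\dot B\Pi\|_\eps\longrightarrow0\,.
\end{equation}
Fix $z\in\mathbb C$ with $\operatorname{Re}z\ne0$, and fix $\eta>0$. By Lemma \ref{core}
there is $B'\in\cS$ with $\|(z-\cL)B'^{\,\dg}-B^\dg\|\le\eta$. Put
$R=zB'-\dot B'-B\in\cA$. By Lemma \ref{comm}, $\|R^\dg\|\le\eta$. Moreover
\[
(z-\cL_\eps)^{-1}(B\Pi)=B'\Pi-(z-\cL_\eps)^{-1}(R\Pi)\,.
\]

Take the scalar product with $B\Pi$. By (\ref{mult}) the first term on the right
contributes $\langle B^\dg,B'^{\,\dg}\rangle$ in the limit. This differs from
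$\langle B^\dg,(z-\cL)^{-1}B^\dg\rangle$ by at most
$\eta\|B^\dg\|/|\operatorname{Re}z|$.

In the second term $\|R\Pi\|_\eps$ is bounded, so (\ref{tight}) allows us to replace
$R\Pi$ by $\cN(R\Pi)$. By (\ref{T2}), the upper limit of the modulus of this term is
also at most $\eta\|B^\dg\|/|\operatorname{Re}z|$. Since $\eta$ is arbitrary,
\[
\big\langle B\Pi,(z-\cL_\eps)^{-1}B\Pi\big\rangle_\eps\longrightarrow
\big\langle B^\dg,(z-\cL)^{-1}B^\dg\big\rangle\,.
\]
The total masses converge by (\ref{mult}). Therefore the spectral measure of $B\Pi$
converges weakly to that of $B^\dg$.

The spectral measures of two vectors $v,v'$ differ in total variation by at most
$\|v-v'\|(\|v\|+\|v'\|)$. So it remains to find, for each $\eta>0$, an element
$B\in\cS$ with
\begin{equation}\label{approx}
\limsup_{\eps\to0}\|(A-B)\Pi\|_\eps\le\eta\,,\qquad\|f-B^\dg\|_{L^2(m)}\le\eta\,.
\end{equation}
For a multiplication operator we can take $B=A$.

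In general, fix a Riemannian metric on $M$. Let $\rho(\xi)$ be its norm on covectors,
and let $\Delta_{\rm R}\ge0$ be its Laplacian with respect to $\mu$. Put
$\Lambda=(1+\Delta_{\rm R})^{1/2}$ and $T=\eps^3\Lambda$. If $P$ is a differential
operator of ordinary order $k$ with principal symbol $p$, then
$\eps^{3k}P\in\cS+\eps\cA$, and its diagonal part is $p$. Terms in $\eps\cA$ are
negligible by (\ref{T1}).

In particular $\langle\Pi,T^{2l}\Pi\rangle_\eps\to\int\rho^{2l}\,dm$ for all $l\ge0$.
Since $\rho$ is bounded on $\Omega$, the method of moments gives
\[
\|b(T)\Pi\|_\eps\to\|b(\rho)\|_{L^2(m)}
\]
for every continuous function $b$ of polynomial growth.

Suppose now that $A=P\Lambda^{-k}$. Since $\rho>0$ on $\Omega$, there are polynomials
$q$ for which $\|1-\rho^kq(\rho^2)\|_{L^2(m)}$ is arbitrarily small. The operator
$B=\eps^{3k}Pq(T^2)$ lies in $\cS+\eps\cA$, and
\[
A-B=A\big(1-T^kq(T^2)\big)\,,\qquad f-B^\dg=f\big(1-\rho^kq(\rho^2)\big)\,.
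\]
This proves (\ref{approx}) for such $A$.

By the Stone--Weierstrass theorem, the symbols of finite sums of such operators are
uniformly dense among the continuous functions on the cosphere bundle. An operator of
order zero with small principal symbol is the sum of an operator of small norm and a
compact operator $A_0$. Finally $\|A_0\Pi\|_\eps\to0$, because $\|A_0\varphi_j\|\to0$.
Thus (\ref{approx}) holds for every $A$.
\end{proof}

\subsection{Equidistribution}

The following lemma combines the standard time averaging argument \cite{Z1,CdV} with a
converse in the spirit of \cite{Su,Z2}.

\begin{lemma}\label{atom}
Let $A$ be as in Theorem \ref{Egorov} and self-adjoint. Then
\[
\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}|\langle\psi_j,A\psi_j\rangle|^2
\longrightarrow0
\]
for every approximate eigenbasis if and only if $\sigma^f(\{0\})=0$.
\end{lemma}

\begin{proof}
Let $(\psi_j)$ be an approximate eigenbasis. Then
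\[
\eta_\lambda:=\lambda^{-1/2}\max_{\lambda_j\le\lambda}\|(\Delta-\lambda_j)\psi_j\|
\longrightarrow0\,.
\]
For $T>0$ put $A_T=T^{-1}\int_0^Te^{it\eps\Delta}Ae^{-it\eps\Delta}\,dt$. If
$\lambda_j\le\lambda/2$, then
\[
|\langle\psi_j,(A-A_T)\psi_j\rangle|\le2T\|A\|\eta_\lambda\,,\qquad
\|(1-\Pi)\psi_j\|\le2\eps\eta_\lambda\,.
\]
Also $\sum_j\|A_T\Pi\psi_j\|^2$ is the squared Hilbert--Schmidt norm of $A_T\Pi$.
Computing this norm in the basis $(\varphi_j)$ and using Theorem \ref{Egorov}, we obtain
\[
\limsup_{\lambda\to\infty}\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda/2}
|\langle\psi_j,A\psi_j\rangle|^2
\le\int\Big(\frac{\sin(Ts/2)}{Ts/2}\Big)^2d\sigma^f(s)\,.
\]
The right side tends to $\sigma^f(\{0\})$ as $T\to\infty$. Since
$N(\lambda)/N(\lambda/2)$ is bounded, the condition is sufficient.

Conversely, let $\sigma^f(\{0\})=3c>0$, and put $\eta_i=2^{-i}$. By Theorem \ref{Egorov}
we can choose $\Lambda_i\ge1$ such that the intervals $J_i=[\eta_i\Lambda_i,2\Lambda_i]$
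are disjoint, $\eta_i\Lambda_i\to\infty$, and
\[
\sigma^A_{\Lambda_i}\big((-\eta_i^2,\eta_i^2)\big)\ge2c\,.
\]
Consider the pairs $(k,j)$ counted by this inequality, with weights $|A_{kj}|^2$. Those
with $\lambda_j\le2\eta_i\Lambda_i$ have total weight at most
$\|A\|^2N(2\eta_i\Lambda_i)=o(N(\Lambda_i))$. For the others, both eigenvalues lie in
$J_i$.

Cut $J_i$ into cells by a grid of mesh $\eta_i\sqrt{\Lambda_i}$. A uniformly random
shift of the grid separates any one of these pairs with probability at most $\eta_i$.
So for large $i$ there is a shift for which the pairs lying in a common cell have total
weight at least $cN(\Lambda_i)$.

In the spectral subspace of each cell, replace the $\varphi_j$ by an orthonormal basis
$\psi_j$ which diagonalizes the compression of $A$. For all other indices put
$\psi_j=\varphi_j$. If $\lambda_j\in J_i$, then
\[
\|(\Delta-\lambda_j)\psi_j\|\le\eta_i\sqrt{\Lambda_i}\le\sqrt{\eta_i\lambda_j}\,.
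\]
Thus $(\psi_j)$ is an approximate eigenbasis. By invariance of the Hilbert--Schmidt
norm,
\[
\sum_{\lambda_j\le2\Lambda_i}|\langle\psi_j,A\psi_j\rangle|^2\ge cN(\Lambda_i)\,,
\]
and this is not $o(N(2\Lambda_i))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{QE} and Corollary \ref{micro}]
By the mean ergodic theorem, $\sigma^f(\{0\})=0$ if and only if the time average of $f$
along $\Phi^t$ vanishes almost everywhere. Apply Lemma \ref{atom} to multiplication by
$f-\langle f\rangle$, for all real $f\in C^\infty(M)$. Together with Lemma
\ref{classical} this proves Theorem \ref{QE}.

For the corollary, apply Lemma \ref{atom} to $A-f_0$. As in the proof of Lemma
\ref{classical}, time averages along $\Phi^t$ and along $W_S$ agree almost everywhere
when $\kappa\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{counter}]
Let $(\varphi_j)$ be a joint eigenbasis. The operator
$B=(-i\eps^3\partial_\theta)^2\in\cS$ is diagonal in it, and $B^\dg=r^2w^{-2}$ by
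(\ref{exnorm}). Put $f=w^{-2}-\langle w^{-2}\rangle$. Under $m/m(\Omega)$ the base point
has distribution $\vol/\vol(M)$ and is independent of $r$. Hence (\ref{mult}) gives
\[
\eps^Q\sum_{\lambda_j\le\lambda}B_{jj}\,\langle\varphi_j,f\varphi_j\rangle
=\langle B\Pi,f\Pi\rangle_\eps\longrightarrow
\langle f^2\rangle\int_\Omega r^2\,dm>0\,.
\]
By the Cauchy--Schwarz inequality the left side is at most
\[
\|B\Pi\|_\eps\,\Big(\eps^Q\sum_{\lambda_j\le\lambda}
|\langle\varphi_j,f\varphi_j\rangle|^2\Big)^{1/2}.
\]
Since $\|B\Pi\|_\eps$ is bounded and $\langle f\rangle=0$, (\ref{var}) fails for this
$f$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBGL} H.~Bahouri, D.~Barilari, I.~Gallagher, M.~L\'eautaud, Spectral
summability for the quartic oscillator with applications to the Engel group,
J.\ Spectr.\ Theory 13 (2023).

\bibitem{Be} L.~Benedetto, preprint on semiclassical measures for the Schr\"odinger
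equation on the Engel group (cited from memory; no result of it is used here).

\bibitem{BH} R.~Bryant, L.~Hsu, Rigidity of integral curves of rank 2 distributions,
Invent.\ Math.\ 114 (1993).

\bibitem{CdV} Y.~Colin de Verdi\`ere, Ergodicit\'e et fonctions propres du laplacien,
Comm.\ Math.\ Phys.\ 102 (1985).

\bibitem{CHT1} Y.~Colin de Verdi\`ere, L.~Hillairet, E.~Tr\'elat, Spectral asymptotics
for sub-Riemannian Laplacians, I: Quantum ergodicity and quantum limits in the
3-dimensional contact case, Duke Math.\ J.\ 167 (2018).

\bibitem{CHT2} Y.~Colin de Verdi\`ere, L.~Hillairet, E.~Tr\'elat, Small-time asymptotics
of hypoelliptic heat kernels near the diagonal, nilpotentization and related results,
Ann.\ H.\ Lebesgue 4 (2021).

\bibitem{CL} Y.~Colin de Verdi\`ere, C.~Letrouit, Propagation of well-prepared states
along Martinet singular geodesics, J.\ Spectr.\ Theory 12 (2022).

\bibitem{CG} L.~Corwin, F.~Greenleaf, \emph{Representations of Nilpotent Lie Groups and
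Their Applications, Part I}, Cambridge University Press, 1990.

\bibitem{DH} S.~Dave, S.~Haller, The heat asymptotics on filtered manifolds,
J.\ Geom.\ Anal.\ 30 (2020).

\bibitem{FF} C.~Fermanian Kammerer, V.~Fischer, Quantum evolution and sub-Laplacian
operators on groups of Heisenberg type, J.\ Spectr.\ Theory 11 (2021).

\bibitem{JS} D.~Jerison, A.~S\'anchez-Calle, Estimates for the heat kernel for a sum of
squares of vector fields, Indiana Univ.\ Math.\ J.\ 35 (1986).

\bibitem{Ka} T.~Kato, On the adiabatic theorem of quantum mechanics,
J.\ Phys.\ Soc.\ Japan 5 (1950).

\bibitem{Me} G.~M\'etivier, Fonction spectrale et valeurs propres d'une classe
d'op\'erateurs non elliptiques, Comm.\ Partial Differential Equations 1 (1976).

\bibitem{Mi} Y.~Mitsumatsu, Geometry and dynamics of Engel structures, preprint, 2018.

\bibitem{Mo1} R.~Montgomery, Hearing the zero locus of a magnetic field,
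Comm.\ Math.\ Phys.\ 168 (1995).

\bibitem{Mo2} R.~Montgomery, \emph{A Tour of Subriemannian Geometries, Their Geodesics
and Applications}, American Mathematical Society, 2002.

\bibitem{Sa} N.~Savale, Spectrum and abnormals in sub-Riemannian geometry: the 4D
quasi-contact case, preprint, 2019.

\bibitem{Sh} A.~Shnirelman, Ergodic properties of eigenfunctions,
Uspekhi Mat.\ Nauk 29 (1974).

\bibitem{ST} H.~Spohn, S.~Teufel, Adiabatic decoupling and time-dependent
Born--Oppenheimer theory, Comm.\ Math.\ Phys.\ 224 (2001).

\bibitem{Su} T.~Sunada, Quantum ergodicity, in \emph{Progress in Inverse Spectral
Geometry}, Birkh\"auser, 1997.

\bibitem{Z1} S.~Zelditch, Uniform distribution of eigenfunctions on compact hyperbolic
surfaces, Duke Math.\ J.\ 55 (1987).

\bibitem{Z2} S.~Zelditch, Quantum transition amplitudes for ergodic and for completely
integrable systems, J.\ Funct.\ Anal.\ 94 (1990).

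\end{thebibliography}

\end{document}
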